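\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cvd}{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\scri}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\title{\bf From the causal boundary to a smooth conformal boundary in vacuum spacetimes with positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every globally hyperbolic spacetime has a causal boundary, whereas a conformal boundary is usually postulated, or constructed from data close to an explicit solution. We derive the second from the first for maximal globally hyperbolic solutions of the four-dimensional vacuum equations with $\Lambda>0$, without symmetry or smallness of the data. There are two parts.

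(I) We characterize intrinsically the ideal points which belong to a smooth conformal boundary. The criterion involves no decay rate and no derivative of the curvature. In particular, a conformal boundary of class $C^2$ is automatically of class $C^\infty$.

(II) A compact Cauchy hypersurface induces a finite measure on the future causal boundary. We prove that almost every ideal point belongs to a smooth conformal boundary, unless the curvature is unbounded in its past.

As an application, every future complete solution with bounded curvature has a non-empty smooth conformal boundary, provided that it has a compact, nowhere contracting Cauchy hypersurface which admits no metric of positive scalar curvature.
\end{abstract}

\tableofcontents

\section{Presentation of the results}

The causal boundary (c-boundary) of Geroch, Kronheimer and Penrose \cite{GKP}, in the form given by Flores, Herrera and S\'anchez \cite{FHS}, is canonical and always available. Penrose's conformal boundary \cite{Pe} carries much more structure, but it need not exist. It is proved in \cite[Th.~4.16]{FHS} that a sufficiently regular conformal boundary agrees with the causal one, and Chru\'sciel \cite{Ch} proved the local uniqueness of its smooth structure. Both results start with a conformal boundary in hand. They leave open the question of existence, pointed out at the beginning of \cite{FHS}: {\em how can one recognize, from the spacetime alone, the ideal points at which there is a conformal boundary?}

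The natural setting for a positive answer is that of the vacuum equations with $\Lambda>0$. There, Friedrich \cite{Fr} proved that data close to those of de Sitter spacetime develop a smooth conformal boundary. Ringstr\"om \cite{Ri} obtained a local stability theorem, and further versions can be found in \cite{An2,Le}. Mondal \cite{Mo} allows large higher derivatives, with a shear which is small at lower order. For arbitrary data, de Sitter asymptotics have been established under symmetry assumptions \cite{Wa,AR,CHSV}. Without symmetry, it is known that suitable topologies prevent a global recollapse \cite{BT,KS}. To our knowledge, no published result produces a conformal boundary for a general class of large data.

We prove the following results for maximal globally hyperbolic vacuum spacetimes of dimension four with $\Lambda>0$.

\begin{itemize}
\item[(A)] {\em Characterization} (Th.~\ref{tA}). An ideal point belongs to a smooth conformal boundary if and only if, around a curve which generates it, the curvature is bounded and some field of observers obeys asymptotically the isotropic Hubble law. As a consequence, $C^2$ conformal boundaries are smooth.

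\item[(B)] {\em Existence} (Th.~\ref{tB}). If the Cauchy hypersurfaces are compact, the renormalized volume defines a finite measure $\mu$ on the future c-boundary. At $\mu$-almost every ideal point the Hubble condition can be dropped: the point belongs to a smooth conformal boundary if and only if the curvature is bounded in its past. A bound in an arbitrarily thin tube around one observer suffices.

\item[(C)] {\em Topology} (Cor.~\ref{cC}). Suppose that $M$ is future complete with bounded curvature, and that a compact Cauchy hypersurface is nowhere contracting and admits no metric of positive scalar curvature. Then the smooth conformal boundary is a non-empty open subset of the c-boundary, and asymptotically all the volume of $M$ ends on it.
\end{itemize}

Statement (B) is a dichotomy. We do not prove that the curvature stays bounded, and we say nothing about a set of measure zero. On the other hand, (B) makes no assumption on the rest of the spacetime, which may contain black holes.

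Statement (A) is a Lorentzian counterpart of the boundary regularity theorem of Chru\'sciel, Delay, Lee and Skinner \cite{CDLS}, and of the intrinsic characterizations of conformally compact metrics by Bahuaud and Gicquaud \cite{BG}. The use of a curvature bound to study the long-time evolution follows Anderson \cite{An1} and Lott \cite{Lo}, who treat $\Lambda=0$.

The plan is as follows. Section \ref{s2} contains the definitions and the results that we quote. In Section \ref{s3} we prove (A). The main point is that the cosmological redshift replaces elliptic regularity, and turns a bound on the curvature into the decay of all the derivatives of the Weyl tensor. Then Friedrich's theorem becomes applicable at a late time. Bel--Robinson energies come from \cite{CK}, and they were used in expanding regions by Schlue \cite{Sc}. In Section \ref{s4} we prove (B) and (C). As in Cheeger and Colding \cite{CC}, almost equality in the volume comparison controls the Hessian of a distance function. This gives the Hubble law in a thin tube, and a density argument enlarges the tube beyond the horizon. The Appendix contains examples about the hypotheses.

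\section{Preliminaries}\label{s2}

Throughout, $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension four and signature $(-+++)$. It satisfies
\[
\Ric=3g,
\]
that is, we normalize $\Lambda=3$. We assume that $M$ is the maximal globally hyperbolic development of its Cauchy hypersurfaces. The curvature $\Rm$ is the sum of the Weyl tensor $W$ and the tensor of constant curvature $1$.

For a future-directed unit timelike vector $w$ we put
\[
g_w=g+2w^\flat\otimes w^\flat,\qquad \Pi_w=g+w^\flat\otimes w^\flat .
\]
We denote by $|\cdot|_w$ the norm given by $g_w$, and by $B(w,r)$ its ball of radius $r$ in the tangent space. We also regard $\Pi_w$ as the projection $X\mapsto X^\perp$ on $w^\perp$. In the de Sitter metric $-dt^2+e^{2t}dx^2$, the field $w=\partial_t$ satisfies the {\em Hubble law} $\nabla w=\Pi_w$.

\subsection{Conformal points of the c-boundary}

A TIP is the past $P=I^-[\gamma]$ of a future-inextendible timelike curve, and an IP is either a TIP or the past of a point. As $M$ is globally hyperbolic, the future points of the c-completion $\overline M$ are the pairs $(P,\emptyset)$, with $P$ a TIP \cite[Th.~3.29]{FHS}. We identify them with $P$.

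The spacetime $M$ is open in $\overline M$ and keeps its topology, and the sets $I^+(p,\overline M)$ are open \cite[Th.~3.27]{FHS}. A sequence with past components $P_n$ converges to $P$ whenever $P\subset\liminf P_n$ and $P$ is a maximal IP in $\limsup P_n$ \cite[Defn.~3.10]{FHS}.

\begin{definition}\label{dconf}
Let $k=2$ or $k=\infty$. A TIP $P$ is a {\em $C^k$ conformal point} if there are an open set $N\subset M$, a $C^{k+1}$ manifold with boundary $\overline N=N\cup\scri$, and a $C^k$ function $\Omega$ on $\overline N$ such that:
\begin{itemize}
\item[(1)] $\Omega$ is smooth and positive on $N$, while $\Omega=0$ and $d\Omega\neq0$ on $\scri$;
\item[(2)] $\hat g=\Omega^2g$ extends to a $C^k$ Lorentzian metric on $\overline N$, for which $\scri$ is spacelike;
\item[(3)] $P$ is generated by a curve with a future endpoint $z\in\scri$.
\end{itemize}
\end{definition}

Near such a point the two completions agree, in the sense of \cite[Th.~4.16]{FHS}.

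\begin{proposition}\label{pident}
If $p\ll z$ is close to $z$, then $V=I^+(p,\overline N)$ is identified with the neighborhood $I^+(p,\overline M)$ of $P$, as a point set, chronologically and topologically. In particular, the smooth conformal points form an open subset $\scri^+$ of the c-boundary.
\end{proposition}

\pf As $\scri$ is spacelike, the sets $V$ form a basis of neighborhoods of $z$, and they have compact closure in $\overline N$ for $p$ close to $z$. A future causal curve of $M$ which starts in $V$ stays in $V$, unless it converges to some $z'\in V\cap\scri$. In that case the Lorentzian distance from $p$ diverges along the curve, because a $\hat g$-timelike segment from $p$ to $z'$ has infinite $g$-length. So the curve has no endpoint in $M$.

Hence $V\cap N=I^+(p,M)$, with the same chronology. The TIPs which contain $p$ are the pasts $P_{z'}$ of the curves ending at the points $z'\in V\cap\scri$, and $P_{z'}$ is determined by $P_{z'}\cap V=I^-(z',V)$. This gives the chronological bijection.

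The sets $I^+(q,V)$ with $q\ll z'$ form a basis at $z'$, and they are open in $\overline M$. Conversely, if $z_n\to z'$ in $V$, then $P_{z'}$ is included in the lower limit of the pasts of the points $z_n$. Moreover, no IP contains $P_{z'}$ properly, since $\scri$ is spacelike. Thus $z_n\to P_{z'}$ in $\overline M$. \cvd

\subsection{Curvature radius}

The following notion is used in \cite{CL}. The {\em curvature radius} of $w\in T_pM$ is at least $r$ if $\exp_p$ is defined on $B(w,r)$ and $|\Rm|\le r^{-2}$ at each point $\exp_p\xi$, $\xi\in B(w,r)$. Here the norm is taken with respect to the parallel transport of $w$ along the radial geodesic.

In this case $\exp_p$ is a local diffeomorphism on a ball $B(w,r_0)$, with $r_0=r_0(r)$. It need not be injective, so we compute in the ball, with the pulled-back metric, and lift to it the objects defined on $M$. Take orthonormal linear coordinates $\xi^a$ with $\partial_0=w$, and let $e_a$ be the radially parallel frame. Integration of the Jacobi equation gives
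\begin{equation}\label{eframe}
|e_a-\partial_a|\le C|\xi|^2,\qquad |\nabla e_a|\le C|\xi|,\qquad C=C(r).
\end{equation}
The same holds on any small star-shaped set where the curvature bound is available. By (\ref{eframe}) and the Jacobi equation, short geodesics in the ball are almost straight, close points are joined by a unique short geodesic, and the exponential maps at nearby points are uniformly bi-Lipschitz.

\subsection{Two results on the Cauchy problem}

Put $D=\{x\in\R^3:|x|\le4\}$ and $\mathcal C=\{(s,x):0\le s\le 3/2,\ |x|\le 4-2s\}$. Let $h_0$ be the Euclidean metric.

\begin{theorem}[Friedrich \cite{Fr,Fr2}]\label{tFr}
Let $(h_n,k_n)$ be smooth solutions of the vacuum constraints on $D$, with $\Lambda=3$, which converge in $C^\infty$ to the de Sitter data $(h_0,h_0)$. For large $n$ there are smooth metrics $\hat g_n$ and smooth functions $\Omega_n$ on $\mathcal C$, converging in $C^2$ to $-ds^2+dx^2$ and $1-s$, such that $\Omega_n^{-2}\hat g_n$ solves $\Ric=3g$ on $\{\Omega_n>0\}$ and induces $(h_n,k_n)$ on $s=0$.
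\end{theorem}

This is the local form of Friedrich's stability theorem. His conformal equations reduce to a symmetric hyperbolic system which is regular at $\Omega=0$ and propagates its constraints. Cauchy stability and finite speed of propagation apply on $\mathcal C$, whose lateral boundary is spacelike.

\begin{theorem}[\cite{CG,Sb,BS}]\label{tmax}
Let $D'\subset M$ be a compact, acausal, spacelike hypersurface, possibly with boundary. Every globally hyperbolic vacuum development of the data on the interior of $D'$ embeds isometrically in $M$, extending the inclusion.
\end{theorem}

Indeed, $D'$ is contained in a spacelike Cauchy hypersurface \cite{BS}. The development can be glued to $M$ along their maximal common development, as in \cite{CG,Sb}, and the maximality of $M$ gives the embedding.

\section{Intrinsic characterization of the conformal points}\label{s3}

\subsection{Main result}

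\begin{definition}\label{dH}
Let $\gamma:[0,\infty)\to M$ be a future-directed timelike curve, parametrized by proper time. An {\em $(\eps,K)$-Hubble frame} along $\gamma$ consists of an open set $\mathcal O\supset\gamma([T,\infty))$, a smooth future-directed unit timelike field $U$ on $\mathcal O$, and a locally Lipschitz function $f$ on $\mathcal O$ such that, in the norms given by $g_U$:
\begin{itemize}
\item[(H1)] $|\nabla U-\Pi_U|\le\eps$, $|\nabla f+U|\le\eps$ almost everywhere, and $|\gamma'(t)-U|\le\eps$ for $t\ge T$.
\item[(H2)] $|\Rm|\le K$.
\item[(H3)] For each $R$, the closed ball of $(\mathcal O,g_U)$ with center $\gamma(t)$ and radius $R$ is compact for all large $t$.
\end{itemize}
\end{definition}

\begin{theorem}\label{tA}
For a TIP $P$ of $M$, the following properties are equivalent:
\begin{itemize}
\item[(i)] $P$ is a smooth conformal point.
\item[(ii)] $P$ is a $C^2$ conformal point.
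\item[(iii)] There are a curve $\gamma$ generating $P$ and a constant $K$ such that $\gamma$ admits an $(\eps,K)$-Hubble frame for every $\eps>0$.
\end{itemize}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is trivial.

\medskip
\noindent{\it Proof of (ii)$\Rightarrow$(iii).} The conformal transformation law of the Ricci tensor gives $\hat g(d\Omega,d\Omega)=-1$ on $\scri$. Put $f=-\log\Omega$, and let $U$ be the future unit normal to its level sets. The transformation laws of the connection and the curvature give, near $z$,
\begin{equation}\label{econf}
\nabla U=\Pi_U+O(\Omega),\qquad \nabla f=-U+O(\Omega),\qquad |\Rm|_U=O(1).
\end{equation}
Let $\gamma$ be the integral curve of $U$ which ends at $z$. The metric $\Omega^2g_U$ is Riemannian and continuous up to $\scri$. So the $g_U$-balls of a fixed radius about $\gamma(t)$ avoid $\scri$ and shrink to $z$, and (H3) follows. \cvd

The rest of this section proves (iii)$\Rightarrow$(i). We fix a Hubble frame with small $\eps$. Unless otherwise stated, norms and distances refer to $g_U$.

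\subsection{Cylinders around the curve}

\begin{lemma}\label{langle}
Assume $|\nabla U-\Pi_U|\le\eps$. Let $\alpha$ be a unit speed geodesic of $g_U$ which starts orthogonally to a vector $w$ with $|w-U|\le\eta$. Then $a=g_U(\dot\alpha,U)$ satisfies
\[
|a(0)|\le\eta,\qquad a'\ge1-a^2-C\eps ,
\]
where $C$ is universal.
\end{lemma}

\pf We have $a(0)=g_U(\dot\alpha,U-w)$ and $a'=\frac12(\mathcal L_Ug_U)(\dot\alpha,\dot\alpha)$. Moreover, $\mathcal L_Ug=2\Pi_U+O(\eps)$ and $\mathcal L_UU^\flat=\nabla_UU^\flat=O(\eps)$. Finally, $\Pi_U(\dot\alpha,\dot\alpha)=1-a^2$. \cvd

Let $\rho$ be the distance to $\gamma([T,\infty))$ in $\mathcal O$. The function $f$ is $2$-Lipschitz, and it grows along $\gamma$ at a rate close to $1$. So, by (H3), for each $R\ge2$ there is $T_R$ such that on $\{\rho\le R+1,\ f\ge T_R\}$ the function $f$ is proper, the closed unit balls are compact, and $\rho$ is realized by geodesics orthogonal to $\gamma$. We put
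\[
Z_R=\{\rho\le R,\ f\ge T_R\},\qquad \Delta_R=Z_R\cap\{f=T_R\}.
\]
The base $\Delta_R$ is compact. A point of $Z_R$ is called {\em late} if $f$ is large enough there. By (H1) and (H2), the curvature radius of $U$ on $Z_R$ has a lower bound which depends only on $K$.

\begin{lemma}\label{lcyl}
(1) The function $\rho$ does not decrease along future causal curves in $\{2\le\rho\le R+1,\ f\ge T_R\}$. Hence, past causal curves can leave $Z_R$ only through $\Delta_R$.

(2) A causal curve of $M$ which joins two late points of $Z_R$ is contained in $Z_R$.
\end{lemma}

\pf (1) By the first variation formula, the right derivative of $\rho$ in a direction $X$ is the minimum of $g_U(\dot\alpha,X)$ over the minimizing geodesics $\alpha$. As $\tanh2>0.96$, Lemma \ref{langle} gives $a\ge0.9$ when $\rho\ge2$. Then $g_U(\dot\alpha,X)\ge0$ for every future causal $X$.

(2) Otherwise, by (1), the initial point $q$ of the curve lies in $J^-(\Delta_R)$. Again by (1), $q$ is reached from $\Delta_R$ by an integral curve of $U$, whose length is at least $(f(q)-T_R)/2$. The Lorentzian distance is bounded on $\Delta_R\times\Delta_R$, so $f(q)$ is bounded. \cvd

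Next we show that the expansion rules out collapse.

\begin{lemma}\label{linj}
There is $r_1=r_1(K)>0$ such that, for each $R$, the map $\exp_q$ is injective on $B(U(q),r_1)$ at all the late points $q\in Z_R$.
\end{lemma}

\pf Let $r'>0$ be small in terms of $K$. We claim that at a late point $q\in Z_R$ there is no $\xi$ with $0<|\xi|\le r'$ and $\exp_q\xi=q$.

Assume that $\xi$ exists. As $f$ takes the same value at both ends of the geodesic loop, (H1) gives
\begin{equation}\label{ehor}
|g(U,\xi)|\le C(\eps+r')|\xi| .
\end{equation}
Let $q_s$ be the integral curve of $-U$ starting at $q$. By the implicit function theorem, $\xi$ continues to a family $\xi_s$ with $\exp_{q_s}\xi_s=q_s$. The variation field of the loops is a Jacobi field which equals $-U$ at both ends. By (H1), the value of $U$ at the end of the loop, transported back to the origin, is $U+\xi_s^\perp+O((\eps+r')|\xi_s|)$. So the Jacobi equation gives
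\[
\frac{D\xi_s}{ds}=-\xi_s^\perp+O\big(\eps|\xi_s|+C(K)r'|\xi_s|\big).
\]
Since $\nabla_Ug_U=O(\eps)$ and (\ref{ehor}) holds for every $s$, we obtain
\[
-3|\xi_s|^2\le\frac d{ds}|\xi_s|^2\le-|\xi_s|^2 .
\]
Thus the family continues, with $\xi_s\neq0$, until $q_s$ reaches $\Delta_R$. There $|\xi_s|\le r'e^{-(f(q)-T_R)/4}$. The sizes of the geodesic loops based on the compact set $\Delta_R$ have a positive lower bound, and the claim follows.

Now take $r_1$ much smaller than $r'$. If two points of $B(U(q),r_1)$ had the same image, the geodesic between them would project to such a loop, based in $Z_{R+1}$. \cvd

\subsection{The redshift estimate}

For a tensor $Y$ with the symmetries of the Weyl tensor, let
\[
Q[Y]_{abcd}=Y_{aecf}Y_b{}^e{}_d{}^f+{}^*Y_{aecf}\,{}^*Y_b{}^e{}_d{}^f
\]
be its Bel--Robinson tensor, and let $Q[Y,Y']$ be the associated symmetric bilinear expression. We use the following facts \cite[Ch.~7]{CK}. The tensor $Q[Y]$ is symmetric and trace-free, and it is non-negative on future causal vectors. The number $Q[Y](U,U,U,U)$ is comparable with $|Y|^2$. The divergence of $Q[Y]$ is bilinear in $Y$ and $\nabla^aY_{abcd}$.

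The value of a Weyl field and its first derivatives at a point are arbitrary. So the last fact is the following algebraic statement. For a one-form $Y_e$ with values in the Weyl tensors, and a Weyl tensor $Y'$,
\begin{equation}\label{ealg}
\big|g^{ae}Q[Y_e,Y']_{abcd}\big|\le C\,|Y'|\,\big|g^{ae}(Y_e)_{abcd}\big| ,
\end{equation}
where the bars denote the norms of the whole tensors.

\begin{proposition}\label{pred}
For each $k$ there is $\eps_k>0$ such that, for any Hubble frame with $\eps\le\eps_k$,
\begin{equation}\label{eint}
\int_{Z_R}e^f|\nabla^iW|^2\,d\vol<\infty\qquad\text{for all } i\le k \text{ and all } R .
\end{equation}
Consequently, for $i\le k-3$, $|\nabla^iW|\to0$ uniformly on $Z_R$ as $f\to\infty$.
\end{proposition}

\pf We argue by induction on $k$. Write $X_I=\nabla_IW$, where $I$ is a multi-index of length $k$, and define
\[
\mathsf P^a=-g_U^{II'}Q[X_I,X_{I'}]^a{}_{bcd}U^bU^cU^d,\qquad \mathsf E=-g(\mathsf P,U).
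\]
Here each pair of derivative indices is contracted with $g_U^{-1}=g^{-1}+2U\otimes U$. The field $\mathsf P$ is future causal or zero, and $\mathsf E$ is comparable with $|\nabla^kW|^2$. Put
\[
\mathsf L=\sum_{j<k}|\nabla^jW|+\sum_{i+j<k}|\nabla^iW|\,|\nabla^jW| .
\]
Contract one of the derivative indices of $\nabla^kW$ or $\nabla^{k+1}W$ with the first index of $W$. By commuting derivatives and using the Bianchi identity $\nabla^aW_{abcd}=0$, the result is $O(\mathsf L)$.

The divergence of $\mathsf P$ consists of three kinds of terms.

(a) When the derivative falls on $X_I$, (\ref{ealg}) gives $O(\mathsf E^{1/2}\mathsf L)$.

(b) When it falls on the three factors $U$, we use $\nabla_aU_b=g_{ab}+U_aU_b+O(\eps)$. As $Q$ is trace-free, we get $-3\mathsf E+O(\eps\mathsf E)$.

(c) When it falls on one of the $k$ factors $g_U^{-1}$, we use
\[
\nabla_ag_U^{ef}=2\big((\Pi_U)_a^eU^f+U^e(\Pi_U)_a^f\big)+O(\eps).
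\]
Take an orthonormal basis with $e_0=U$. Fix the other $k-1$ derivative indices, and denote by $Y_e$ the resulting components of $\nabla^kW$. Up to $O(\eps\mathsf E)$, the contribution is the sum, over the fixed indices, of
\[
-4\sum_{i=1}^3Q[Y_i,Y_0](e_i,U,U,U).
\]
By (\ref{ealg}) with $Y'=Y_0$, this equals $-4Q[Y_0](U,U,U,U)+O(\mathsf E^{1/2}\mathsf L)$. The main term is non-positive.

Since $0\le\mathsf P(f)\le(1+C\eps)\mathsf E$, for $\eps$ small in terms of $k$ we obtain
\begin{equation}\label{ediv}
\dv(e^f\mathsf P)\le e^f(-\mathsf E+C_k\mathsf L^2).
\end{equation}
Multiply (\ref{ediv}) by $\chi(\rho)\psi(f)$ and integrate. Here $\chi$ decreases from $1$ to $0$ on $[R,R+1]$. The function $\psi$ increases from $0$ to $1$ on a fixed late interval, and then decreases to $0$ on $[T',T'+1]$. By Lemma \ref{lcyl}(1), $\mathsf P(\chi(\rho))\le0$, and also $\mathsf P(\psi(f))\le0$ on the last interval. Letting $T'\to\infty$,
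\[
\int_{Z_R}e^f\mathsf E\le C+C_k\int_{Z_{R+1}}e^f\mathsf L^2 ,
\]
where $C<\infty$ comes from a compact region.

It remains to see that the last integral is finite. For $k=0$ we have $\mathsf L=0$. The linear terms of $\mathsf L$, and the products with $i=0$ or $j=0$, are controlled by (H2) and the induction hypothesis. In the other products, $1\le i,j\le k-2$.

By Lemma \ref{linj} and (\ref{eframe}), the late part of $Z_{R+1}$ is covered, with bounded overlap, by uniformly bi-Lipschitz images $B$ of a Euclidean ball. As $\nabla g_U$ is bounded, $|d|Y||\le|\nabla Y|+C|Y|$ for any tensor $Y$. So the Sobolev inequality $H^1\subset L^4$ gives
\[
\int_B|\nabla^iW|^2|\nabla^jW|^2\le C\Big(\int_B\sum_{l<k}|\nabla^lW|^2\Big)^2 .
\]
By induction, the integrals on the right are uniformly bounded, and they are summable with the weight $e^f$. This proves (\ref{eint}). The last assertion follows from $H^1\subset L^4$, $W^{1,4}\subset L^8$ and $W^{1,8}\subset L^\infty$ on the same balls. \cvd

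\subsection{End of the proof of Theorem \ref{tA}}

Choose Hubble frames $(U_n,f_n)$ with $\eps\le\min(1/n,\eps_{n+3})$. Then choose $t_n$ so large that the ball of radius $n$ about $\gamma(t_n)$ is compact, consists of late points for Lemmas \ref{lcyl} and \ref{linj}, and satisfies $|\nabla^iW|\le1/n$ for $i\le n$. Normalize $f_n(\gamma(t_n))=0$.

In the normal charts of radius $r_1$, the components of $g$ and the transition maps are bounded in every $C^k$, uniformly for large $n$. The fields $U_n$ and the functions $f_n$ are uniformly Lipschitz. So the usual Cheeger--Gromov construction applies to these atlases (see \cite{Ha}). After passing to a subsequence, we obtain a connected pointed limit $(M_\infty,g_\infty,U_\infty,f_\infty)$ and embeddings $\Phi_n$ of an exhaustion of $M_\infty$ into $M$. The metrics $\Phi_n^*g$ converge in $C^\infty$, and $U_n$, $f_n$ converge locally uniformly. The Riemannian metric associated to $U_\infty$ is complete, and each of its balls of some fixed radius lies in a chart.

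The metric $g_\infty$ has constant curvature $1$. Moreover, $\nabla U_\infty=\Pi_{U_\infty}$ and $\nabla f_\infty=-U_\infty$ hold weakly, and hence smoothly. The flow of $U_\infty$ gives
\[
M_\infty=\R\times F,\qquad g_\infty=-dt^2+e^{2t}h,
\]
with $h$ complete and flat. A non-contractible loop of $F$ would become arbitrarily short as $t\to-\infty$, and then it would lie in a chart. So $F=\R^3$, and we put the base point at $(0,0)$.

The data on $D_n=\Phi_n(\{0\}\times D)$ converge smoothly to $(h_0,h_0)$. Let us check that $D_n$ is acausal for large $n$. By Lemma \ref{lcyl}(2), a causal curve joining two points of $D_n$ stays in a cylinder, where its $g_{U_n}$-length is at most twice the increment of $f_n$. This increment tends to $0$. So the curve stays in a region where $t\circ\Phi_n^{-1}$ is a time function, which is absurd.

Apply Theorem \ref{tFr} to $D_n$. The part of $\mathcal C$ where $\Omega_n>0$, without its lateral boundary, is a future development of the interior of $D_n$. By Theorem \ref{tmax}, it embeds in $M$. The curve $\gamma$ crosses $D_n$ near its center. As $\hat g_n$ and $\Omega_n$ are close to $-ds^2+dx^2$ and $1-s$, the curve stays away from the lateral boundary and ends on the smooth spacelike hypersurface $\{\Omega_n=0\}$. So $P$ is a smooth conformal point. \cvd

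Summing up, a conformal point is detected by the curvature and by the first derivative of a field of observers. Its higher regularity is a consequence of the field equations.

\section{Existence of the conformal boundary}\label{s4}

From now on, $S$ is a compact, smooth, spacelike Cauchy hypersurface of $M$.

\subsection{A measure on the c-boundary}

Let $\tau$ be the Lorentzian distance from $S$ on $I^+(S)$, and let $\gamma_x$ be the future unit normal geodesic at $x\in S$. We recall some standard facts \cite{AGH,TG}. The function $\tau$ is continuous and locally semiconvex. Every $q\in I^+(S)$ is reached by some $\gamma_x$ with length $\tau(q)$. The final tangent vector of any such geodesic will be called a {\em velocity} at $q$, and denoted by $u$.

Let $t_c(x)\in(0,\infty]$ be the time up to which $\gamma_x$ exists and maximizes the distance to $S$. If $t_c(x)=\infty$, then $\gamma_x$ is a {\em ray}. The map $(x,t)\mapsto\gamma_x(t)$ is a diffeomorphism from $\{0<t<t_c(x)\}$ onto an open set of full measure. On this set,
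\[
u=-\nabla\tau,\qquad d\vol=J(x,t)\,dt\,dx,\qquad \nabla u=\tfrac H3\Pi_u+\sigma,\qquad H=J'/J ,
\]
where $\sigma$ is trace-free.

We will use two consequences of the reverse triangle inequality. First, $\tau$ increases along a timelike curve by at least its length. Second, let $u$ be a velocity at $q$, and let $q'$ be a slightly earlier point of its geodesic. Then $\tau(q')$ plus the local distance from $q'$ is a smooth lower support function for $\tau$ at $q$, with gradient $-u$. By the Jacobi equation, its Hessian is at least $-Cg_u$ whenever the curvature is bounded, in a parallel frame, along a final segment of definite length.

Put $m=e^{-3t}J$ for $t<t_c(x)$, and $m=0$ afterwards. Integration by parts along the normal geodesics gives, in the sense of distributions,
\begin{equation}\label{ediv2}
\dv\,u=H\,d\vol-\nu_s .
\end{equation}
Here $\nu_s$ is the image of the measure $J(x,t_c(x))\,dx$ under $x\mapsto\gamma_x(t_c(x))$, restricted to those $x$ for which this point exists.

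\begin{proposition}\label{pnu}
The function $m$ is bounded, and $j(x)=\lim_{t\to\infty}m(x,t)$ exists. The following measure on $\{\tau>1\}$ is finite:
\[
\nu=e^{-3\tau}\Big[\big(|H-3|+\min(|\sigma|^2,1)\big)\,d\vol+\nu_s\Big].
\]
\end{proposition}

\pf For $y=J^{1/3}$, the Raychaudhuri equation reads
\begin{equation}\label{eray}
y''=(1-|\sigma|^2/3)\,y\le y .
\end{equation}
So $y\le Ce^t$ and $H\le3\coth t$, uniformly in $x$. As $m'=(H-3)m$, the positive part of $m'$ is at most $Ce^{-2t}$ for $t\ge1$. Thus $m$ has uniformly bounded variation on $[1,\infty)$, including its jump at $t_c$. This gives the limit $j$, and controls the terms $|H-3|$ and $\nu_s$.

The function $b=e^{-t}(y'+y)$ satisfies $b'=-e^{-t}y|\sigma|^2/3$. If $t+1<t_c$, then $y'(t)>-2y(t)$, since otherwise (\ref{eray}) would force $y$ to vanish before $t+1$. So $b\ge-C$ on $[0,t_c-1)$. Therefore $\int_0^{t_c-1}m|\sigma|^2dt\le C$, and the last unit of time contributes at most $\sup m$ to the truncated integral. \cvd

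\begin{definition}
A ray $\gamma_x$ is {\em inflating} if $j(x)>0$. We put $P_x=I^-[\gamma_x]$, and denote by $\mu$ the image of $j(x)\,dx$ under $x\mapsto P_x$.

A ray is {\em tame} if the curvature radius of $\gamma_x'(t)$ has a positive lower bound for large $t$. We say that {\em the curvature is bounded} in a set $A$ if $|\Rm|_u$ is bounded over all the velocities $u$ at the points of $A\cap\{\tau\ge1\}$.
\end{definition}

By dominated convergence, the total mass of $\mu$ is
\begin{equation}\label{emass}
\int_Sj\,dx=\lim_{t\to\infty}3e^{-3t}\,\vol\{0<\tau\le t\}.
\end{equation}
So $\mu\ne0$ exactly when the volume grows at the de Sitter rate, which is the largest possible one. This property is independent of $S$.

\subsection{Main result}

\begin{theorem}\label{tB}
For almost every $x\in S$ with $j(x)>0$, the following properties are equivalent:
\begin{itemize}
\item[(a)] $P_x$ is a smooth conformal point.
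\item[(b)] The curvature is bounded in $P_x$.
\item[(c)] The ray $\gamma_x$ is tame.
\end{itemize}
\end{theorem}

The first two implications hold for every ray.

\medskip
\noindent{\it Proof of (a)$\Rightarrow$(b).} Take a small neighborhood $V\subset\{\tau>1\}\cup\scri$ as in Proposition \ref{pident}. A timelike curve contained in $P_x$ can enter $V$ only through the set $A=\partial V\cap J^-(z,\overline N)$, which is a compact subset of $M$. So $P_x\setminus V\subset J^-(A)$. The set $J^-(A)\cap\{\tau\ge1\}$ is compact, and so is the set of velocities at its points.

Inside $V$, (\ref{econf}) shows that the function $a=-g(u,U)$ satisfies $a'=1-a^2+O(\Omega a^2)$ along each normal geodesic. So $a$ stays bounded, and (\ref{econf}) gives (b). \cvd

\noindent{\it Proof of (b)$\Rightarrow$(c).} Let $c$ be a past-directed unit geodesic which starts at a late point $p$ of the ray, with rapidity at most $1$ with respect to it. This geodesic lies in $P_x$, and so do the maximizing geodesics which reach it from $S$. Put $a(s)=g(u,\dot c(s))\ge1$.

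While $\tau\ge2$, the function $\tau\circ c$ has lower supports with slope $-a$ and second derivative at least $-Aa^2$, where $A$ depends only on the curvature bound. So $G=\exp(A\,\tau\circ c)$ is convex, and $-AaG$ is a subgradient. Hence
\[
a(s)G(s)\le a(0)G(0),\qquad G(s)\ge\big(1-Aa(0)s\big)G(0).
\]
Thus $a\le2a(0)$ up to a definite length $s_0$. The geodesic exists up to this length, since $J^-(p)\cap J^+(S)$ is compact.

Therefore the curvature is bounded in the radially parallel frame on a solid cone of $T_pM$ of definite size. After reducing $s_0$, (\ref{eframe}) holds on this cone. The cone contains a ball of definite radius about the point of its axis at distance $s_0/2$ from $p$. So the curvature radius of the ray at that point is bounded below. \cvd

To prove (c)$\Rightarrow$(a), we construct Hubble frames. Up to a null set, the tame inflating rays are covered by countably many compact sets $E\subset S$ with the following property: there are $r>0$ and $T_0\ge3$ such that $\gamma_x'(t)$ has curvature radius at least $r$ for all $x\in E$ and $t\ge T_0$. We fix one such set and put
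\[
\Gamma=\{\gamma_x(t):x\in E,\ t\ge T_0\},\quad B_p(\delta)=B(u(p),\delta),\quad \Gamma_\delta=\bigcup_{p\in\Gamma}\exp_pB_p(\delta).
\]
In the next two subsections, the constants $C$ depend only on $r$. Vectors in $B_p(\delta)$ are compared by means of their components in the frame $e_a$, and $\xi^\perp=(0,\xi^1,\xi^2,\xi^3)$.

\subsection{The Hubble law in a thin tube}

\begin{lemma}\label{llocal}
There is $\delta_0=\delta_0(r)>0$ such that, for all $p\in\Gamma$, the following holds in $B_p(\delta_0)$.
\begin{itemize}
\item[(1)] Every velocity at $\xi$ satisfies $|u-e_0|\le C|\xi|^{1/3}$.
\item[(2)] For every geodesic $c:[0,1]\to B_p(\delta_0)$ and any velocities at its ends,
\[
g\big(u(c(1)),\dot c(1)\big)-g\big(u(c(0)),\dot c(0)\big)\le C|\dot c(0)|^2 .
\]
\item[(3)] The field $u$ has bounded variation and, as measures, for every $\eta\in(0,1]$,
\[
|\nabla u-\Pi_u|\le C\eta\,d\vol+C\eta^{-1}e^{3\tau}\nu .
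\]
\end{itemize}
\end{lemma}

\pf (1) Put $t=\tau(p)$ and $\ell=|\xi|^{1/3}$. On the axis we have $\tau=t+\xi^0$, so $\tau(\xi)\ge t-C\ell^3$. Write $u=(\cosh\beta,\theta\sinh\beta)$ with $|\theta|=1$, and put $s=1/\cosh\beta$.

Follow the maximizing geodesic backwards for a proper time $\ell s$. By (\ref{eframe}), we reach a point $\xi'=-\ell(1,\theta\tanh\beta)+O(\ell^3)$, and $\tau(\xi')=\tau(\xi)-\ell s$. The straight segment from $\xi'$ to the axis point $(\ell,0)$ is timelike, with length $\ell\sqrt{3+s^2}+O(\ell^3)$. Hence
\[
t+\ell\ge t-\ell s+\ell\sqrt{3+s^2}-C\ell^3 .
\]
As $\sqrt{3+s^2}-s-1\ge(1-s)/2$ on $[0,1]$, we get $1-s\le C\ell^2$. So $\beta\le C\ell$.

(2) By (1), a final segment of definite length of each maximizing geodesic stays in the region where (\ref{eframe}) holds. So $\tau$ has lower supports with Hessian at least $-C$ at every point of $B_p(\delta_0)$. The claim is the resulting monotonicity of the slopes of $\tau\circ c$.

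(3) By the same lower bound, $\nabla u=-\mathrm{Hess}\,\tau$ is a measure and it is bounded from above. So its absolutely continuous part satisfies $|\nabla u|\le C(1+|H|)$. Where $|H-3|>1$, this is at most $C|H-3|$. Where $|H-3|\le1$, the shear is bounded, and $|\sigma|\le\eta+C\eta^{-1}\min(|\sigma|^2,1)$.

The singular part of $\nabla u$ is negative semidefinite, and its trace is $-\nu_s$ by (\ref{ediv2}). Apply the product rule for functions of bounded variation \cite[Sect.~3.10]{AFP} to $g(u,u)=-1$. It shows that the singular part annihilates the mean of the one-sided limits of $u$, which is a vector close to $e_0$. A semidefinite form with this property has norm at most $C$ times the absolute value of its trace. \cvd

The next lemma replaces a covering argument, and needs no injectivity radius. Choose a velocity $u(y)$ at each point $y$, in a Borel way. For a Borel measure $\lambda$ on $M$, let $\lambda_s(y)$ be the mass of $B(u(y),s)$ for the pull-back of $\lambda$ by $\exp_y$.

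\begin{lemma}\label{lmass}
For $s\le\delta_0/4$ we have $\int_{\Gamma_{\delta_0/2}}\lambda_s(y)\,d\vol(y)\le Cs^4\lambda(M)$.
\end{lemma}

\pf The map $(y,\xi)\mapsto(y,\exp_y\xi)$ is a local diffeomorphism at the pairs under consideration. Pull back the measure $\vol\times\lambda$, and integrate first over the pairs with a fixed endpoint $q$. By reversing the geodesic, these pairs are parametrized by vectors $\xi'\in T_qM$ with $y=\exp_q\xi'$. By Lemma \ref{llocal}(1), $\xi'\in B(u(q),2s)$, and the Jacobian of $\exp_q$ at $\xi'$ is bounded. So the inner integral is at most $Cs^4$. \cvd

\begin{lemma}\label{lpoint}
For almost every $x\in E$ and every small $\delta>0$, if $t$ is large then all the velocities in $B_{\gamma_x(t)}(\delta)$ satisfy
\begin{equation}\label{epoint}
|u-e_0-\xi^\perp|\le C\delta^{16/15}.
\end{equation}
\end{lemma}

\pf Apply Lemma \ref{lmass} to $\nu$, and integrate only over $\Gamma$, where $d\vol=e^{3t}m\,dt\,dx$. As $m\to j>0$, for almost every $x\in E$,
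\[
\int_{T_0}^\infty e^{3t}\nu_{\delta_0/4}(\gamma_x(t))\,dt<\infty .
\]
The ball of radius $\delta_0/8$ at $\gamma_x(t)$ embeds in the ball of radius $\delta_0/4$ at $\gamma_x(t')$ when $|t-t'|\le\delta_0/16$. Hence $e^{3t}\nu_{\delta_0/8}(\gamma_x(t))\to0$.

Let $F=u-\xi^\perp$, regarded as an $\R^4$-valued function on $B_{\gamma_x(t)}(2\delta)$. By (\ref{eframe}) and Lemma \ref{llocal}(1), (3), with $\eta=\delta^{1/3}$, the total variation of $F$ is at most $C\delta^{4+1/3}$ for large $t$. By the Poincar\'e inequality, the average of $|F-\bar F|$ is at most $C\delta^{4/3}$, where $\bar F$ is the mean of $F$.

Now fix a point $\xi$ with $|\xi|<\delta$, and any velocity at it. Let $\xi'$ be the endpoint of the geodesic from $\xi$ with a small initial velocity $\zeta$. Lemma \ref{llocal}(2) and (\ref{eframe}) give
\[
\langle F(\xi')-F(\xi),\zeta\rangle\le C|\zeta|^2 ,
\]
where $\langle\cdot,\cdot\rangle$ is the Minkowski product. Choose a Euclidean unit vector $\theta$ with $\langle\bar F-F(\xi),\theta\rangle=|\bar F-F(\xi)|$. Average the inequality over the ball of vectors $\zeta$ with center $2\kappa\delta\theta$ and radius $\kappa\delta$, for small $\kappa$. This yields
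\[
|\bar F-F(\xi)|\le C\kappa\delta+C\kappa^{-4}\delta^{4/3}.
\]
Take $\kappa=\delta^{1/15}$, and recall that $F(0)=e_0$. \cvd

\subsection{Construction of the Hubble frames}

Fix a small $\delta$ and put $\eps=\delta^{1/15}$. After a further countable decomposition of $E$, up to a null set, and an increase of $T_0$, we can assume that (\ref{epoint}) holds on $B_p(20\delta)$ for all $p\in\Gamma$.

\begin{lemma}\label{lU}
On $\mathcal O=\Gamma_{5\delta}$ there is a smooth unit timelike field $U$ such that $|\nabla U-\Pi_U|\le C\eps$, $|\Rm|_U\le C$, and $|U-u|\le C\eps\delta$ for every velocity $u$.
\end{lemma}

\pf For $y\in\Gamma_{10\delta}$ and $\xi\in B(u(y),\delta)$, let $X_y(\xi)$ be the parallel transport of $u(y)+\Pi_{u(y)}\xi$ along the radial geodesic. By (\ref{eframe}) and (\ref{epoint}), this field on the ball satisfies
\[
|\nabla X_y-\Pi_u|\le C\delta^{1/3},\qquad |X_y-u|\le C\eps\delta .
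\]
Take a smooth function $\varphi_0\ge0$ supported in $(-1,1)$, with $\varphi_0(0)>0$, and put $\varphi=\varphi_0(|\xi|_{u(y)}^2/\delta^2)$. For $q\in\mathcal O$ define
\[
\tilde U(q)=\int\varphi\,X_y(\xi)\,d\vol(y)\Big/\int\varphi\,d\vol(y),
\]
where the integrals run over all the pairs $(y,\xi)$ as above with $\exp_y\xi=q$.

Lift $q$ to a point $\tilde q$ of some $B_p(5\delta)$. By reversing geodesics, as in Lemma \ref{lmass}, these pairs correspond exactly to the points $\tilde y\in B_p(7\delta)$ which are joined to $\tilde q$ by a geodesic with initial velocity in $B(u(\tilde y),\delta)$. So, locally, $\tilde U$ is an average over $\tilde y$ of smooth functions of $\tilde q$. The denominator is at least $\delta^4/C$, and $|d\varphi|\le C/\delta$. Therefore $\tilde U$ is smooth, $|\tilde U-u|\le C\eps\delta$, and
\[
\nabla\tilde U=\frac{\int\varphi\,\nabla X_y+\int d\varphi\otimes(X_y-\tilde U)}{\int\varphi}=\Pi_u+O(\eps).
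\]
We take as $U$ the normalization of $\tilde U$. \cvd

With $f=\tau$, conditions (H1) and (H2) hold along each ray of $E$, with constants $C\eps$ and $C$. So far, the field $U$ is defined only in thin tubes. The next lemma shows that, at late times, these tubes cover arbitrarily large balls around a typical ray.

\begin{lemma}\label{llarge}
Condition (H3) holds along $\gamma_x$ for almost every $x\in E$.
\end{lemma}

\pf Let $d$ be the distance to $\Gamma$ in $(\mathcal O,g_U)$. Paths of length at most $4\delta$ which start at $p\in\Gamma$ lift to $B_p(5\delta)$. So the sets $\{d\le4\delta,\ \tau\le T\}$ are compact, and $d$ is realized by geodesics on them. Moreover, $\min(d,4\delta)$ extends continuously to $M$.

{\em Step 1: the layer $L=\{\delta\le d\le3\delta\}$ has finite measure for $\lambda=e^{-3\tau}d\vol$.} At a point of $L$ with $\tau\ge T_0+1$, every minimizing geodesic $\alpha$ starts orthogonally to a ray. Lemma \ref{langle}, with $\eta=C\eps\delta$, gives $g_U(\dot\alpha,U)\ge\delta/2-C\eps\delta$ at its endpoint. Since $|U-u|\le C\eps\delta$, the function $d$ increases at a rate at least $\delta/4$ along any maximizing normal geodesic, while it is in $L$ and $\tau\ge T_0+1$. So each of these geodesics spends at most $8$ units of time there. As $\lambda=m\,dt\,dx$ and $m$ is bounded, $\lambda(L)<\infty$.

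{\em Step 2: so does every bounded neighborhood of the layer.} Let $Y_s$ be the set of points which can be joined to $\{d=2\delta\}$ by a path of length at most $s$ contained in $\{d\le2\delta\}$. Let $A_s$ be the open $\delta/2$-neighborhood of $Y_s$. Then $A_0\subset L$.

A point $y\in A_{s+\delta/4}$ is at distance less than $3\delta/4$ from $Y_s$. So $B(u(y),2\delta)$ contains a ball of radius $\delta/4$ which is mapped into $A_s$. Lemma \ref{lmass}, applied to the restriction of $\lambda$ to $A_s$, gives
\[
\lambda(A_{s+\delta/4})\le C\lambda(A_s).
\]
Hence $\lambda(A_s)<\infty$ for all $s$.

{\em Step 3.} As $m\to j>0$ on $E$, for almost every $x\in E$ and every $s$ the set $\{t\ge T_0:\gamma_x(t)\in Y_s\}$ has finite measure. If $\gamma_x(t)\in Y_R$, then $\gamma_x([t,t+1])\subset Y_{R+2}$. So $\gamma_x(t)\notin Y_{R+1}$ for large $t$. Then the closed ball of radius $R$ about $\gamma_x(t)$ is contained in $\{d\le2\delta\}$, and $\tau$ is bounded on it. Thus it is compact. \cvd

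\noindent{\it End of the proof of Theorem \ref{tB}.} Let $\delta$ run through a sequence which tends to $0$. Outside a countable union of null sets, each tame inflating ray admits $(\eps,K)$-Hubble frames for arbitrarily small $\eps$, with $K=K(r)$. Theorem \ref{tA} gives (a). \cvd

\subsection{A topological condition}

It remains to give a condition which ensures $\mu\neq0$. The role of the scalar curvature is the one found in \cite{BT,KS}; see also \cite{GL} for the use of barriers. Mean curvatures refer to the future normal, so that $H>0$ means expansion. We consider the following property.

\begin{itemize}
\item[(Cr)] For every $t$ there is a smooth spacelike Cauchy hypersurface $S'\subset I^+(S)$ whose mean curvature is at most $-3$ at the points where $\tau\le t$.
\end{itemize}

This property allows singularities of crushing type. It holds if $M$ is future timelike geodesically complete, because then $\{0<\tau\le t\}$ has compact closure and $S'$ can be chosen beyond it.

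We use Gerhardt's theorem \cite{Ge} in the following form. Let $S'\subset I^+(S)$ be a smooth spacelike Cauchy hypersurface, and let $\mathcal H$ be a smooth function with $H_S>\mathcal H$ on $S$ and $H_{S'}<\mathcal H$ on $S'$. Then there is a smooth spacelike Cauchy hypersurface between $S$ and $S'$ with mean curvature $\mathcal H$.

\begin{proposition}\label{ptop}
Assume that (Cr) holds, that $H_S>-3$, and that $S$ admits no metric of positive scalar curvature. Then $\mu\ne0$.
\end{proposition}

\pf Assume that $j=0$ almost everywhere. By dominated convergence,
\[
A(t):=e^{-3t}\int_S\ \sup_{s<\min(t,t_c(x))}J(x,s)\,dx\longrightarrow0 .
\]
Let $\Sigma\subset I^+(S)$ be a smooth spacelike Cauchy hypersurface, and put $t=\max_\Sigma\tau$. Every point of $\Sigma$ has the form $\gamma_x(s(x))$ with $s(x)\le\min(t,t_c(x))$. By the Gauss lemma, the Jacobian of $x\mapsto\gamma_x(s(x))$ is at most $J(x,s(x))$. So
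\begin{equation}\label{eup}
\vol(\Sigma)\le e^{3t}A(t).
\end{equation}

Fix a Cauchy hypersurface $S_-\subset I^-(S)$. Let $C_0$ bound the lengths of the timelike curves between $S_-$ and $S$, and put
\[
v_0=\inf_{x\in S}\vol\big(I^-(x)\cap I^+(S_-)\big)>0 .
\]
We claim that
\begin{equation}\label{elow}
H_\Sigma\ge3\ \text{ on }\ \Sigma\cap\{\tau\ge t-C_0\}\quad\Longrightarrow\quad\vol(\Sigma)\ge3v_0e^{3t}.
\end{equation}
Choose $x\in S$ with $\gamma_x(t)\in\Sigma$. Each point of $I^-(x)\cap I^+(S_-)$ is joined to $\Sigma$ by a longest geodesic, of length at least $t$. This geodesic is normal to $\Sigma$ at a point where $\tau\ge t-C_0$. Along it, towards the past, the cube root $y$ of the Jacobian satisfies $y''\le y$, $y(0)=1$ and $y'(0)\le-1$. So $y\le e^{-s}$, and $v_0\le\vol(\Sigma)\int_t^\infty e^{-3s}ds$. This proves (\ref{elow}).

Choose $t_*>0$ such that $A<3v_0$ on $[t_*,\infty)$, and put $t_1=t_*+C_0$. Take $S'$ as in (Cr) for $t_1+1$, and a number $H_0\in(-3,3)$ with $H_0<\min H_S$. Choose a smooth function $\mathcal H\ge H_0$ such that
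\[
\begin{array}{ll}
\mathcal H=H_0\ \text{ on } S, & \mathcal H\ge3\ \text{ on }\{\tau\ge t_*\},\\[2pt]
\mathcal H\le3\ \text{ on }\{\tau\le t_1\},\qquad & \mathcal H>\max H_{S'}\ \text{ on }\{\tau\ge t_1+1\}.
\end{array}
\]
Gerhardt's theorem gives a hypersurface $\Sigma$ with mean curvature $\mathcal H$. By (\ref{eup}) and (\ref{elow}), $\max_\Sigma\tau<t_1$. So $-3<H_\Sigma\le3$, and the Hamiltonian constraint gives
\[
\mathrm{Scal}_\Sigma=|\sigma_\Sigma|^2+\tfrac23(9-H_\Sigma^2)\ge0 ,
\]
where $\sigma_\Sigma$ is the trace-free second fundamental form.

On a closed manifold without metrics of positive scalar curvature, a metric of non-negative scalar curvature is Ricci-flat \cite[Ch.~4]{Be}. So the metric $h$ of $\Sigma$ is flat, $H_\Sigma=3$ and $\sigma_\Sigma=0$. By maximality, the future of $\Sigma$ is $(0,\infty)\times\Sigma$ with the metric $-ds^2+e^{2s}h$, and $\tau\le s+t_1$ there. Then the limit in (\ref{emass}) is positive, a contradiction. \cvd

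\begin{corollary}\label{cC}
Under the hypotheses of Proposition \ref{ptop}, either $\scri^+\neq\emptyset$, or the curvature is unbounded in the past of each member of a family of rays of positive measure.

In particular, assume that $M$ is future timelike geodesically complete with bounded curvature in $I^+(S)$, that $H_S>-3$, and that $S$ admits no metric of positive scalar curvature. Then $\scri^+$ is a non-empty open subset of the c-boundary, of full $\mu$-measure. Moreover, let $\mathcal G$ be the set of points from which every future-inextendible timelike curve ends on $\scri^+$. Then
\[
\lim_{t\to\infty}\frac{\vol(\mathcal G\cap\{0<\tau\le t\})}{\vol\{0<\tau\le t\}}=1 .
\]
\end{corollary}

\pf The first assertions follow from Theorem \ref{tB} and Propositions \ref{pident} and \ref{ptop}. By Proposition \ref{pident}, a ray which ends on $\scri^+$ eventually lies in $\mathcal G$. So dominated convergence gives the limit (\ref{emass}) also for the volume of $\mathcal G\cap\{0<\tau\le t\}$. \cvd

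The topological hypothesis holds, for example, for the $3$-torus and for the closed hyperbolic $3$-manifolds.

Summing up, at almost every ideal point the only obstruction to the existence of the conformal boundary is unbounded curvature. Whether this obstruction can occur on a set of positive $\mu$-measure remains open.

\subsection{Appendix: examples on the hypotheses}

\begin{itemize}
\item[1.] {\em Nariai spacetime.} The product of a two-dimensional de Sitter spacetime and a round sphere, both of radius $1/\sqrt3$, is complete and has bounded curvature. For its totally geodesic Cauchy hypersurface $S=\mathbb S^1\times\mathbb S^2$ we have $J=\cosh(\sqrt3\,t)$, so $\mu=0$. The invariant $W_{abcd}W^{abcd}$ is a non-zero constant, whereas it tends to zero at a conformal point. So there are no conformal points. Thus the restriction to inflating rays in Theorem \ref{tB}, and the topological hypothesis in Corollary \ref{cC}, cannot be dropped.

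\item[2.] {\em A contracting torus.} The metric $-dt^2+e^{-2t}h$ on $\R\times\mathbb T^3$, with $h$ flat, has constant curvature and satisfies (Cr). Its slices have $H=-3$ and futures of finite volume. So $\mu=0$ and there are no future conformal points. Thus the inequality $H_S>-3$ in Proposition \ref{ptop} must be strict.

\item[3.] {\em Schwarzschild--de Sitter spacetime.} Its spatially compact quotients have both conformal points and ideal points at the singularity of the black hole. So $\scri^+$ may be a proper subset of the future c-boundary even when $\mu\neq0$.
\end{itemize}

\end{document}
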